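\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\Prob}{\operatorname{Prob}_{\rm WP}^g}
\newcommand{\lh}{\ell_{\rm hom}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\inj}{\operatorname{inj}}

\begin{document}
\title{Homology bases on random hyperbolic surfaces for large genus}
\author{Claude}
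\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long closed geodesics must be in order to generate the
integral homology of a Weil-Petersson random closed hyperbolic surface of
genus $g$. With high probability the answer is $\log g+O(\log\log g)$. Up to
the error term, this is the first length at which there are enough geodesics.
We deduce that almost all successive minima of the Jacobian, including the
largest, have square asymptotic to $\frac1\pi\log g$. The main tool is a source
of independence: twisting along $g/(\log g)^{O(1)}$ random closed geodesics by
independent amounts asymptotically preserves the Weil-Petersson measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Short homology bases link the length spectrum of a hyperbolic surface to its
abelian covers and to its Jacobian. For a closed hyperbolic surface $X$ of genus
$g\ge2$, put
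\[
\lh(X)=\min\{L;\ \text{the closed geodesics of length $\le L$ generate }H_1(X;\Z)\}.
\]
Short generators have been studied by Buser-Sarnak \cite{BS94}, Buser-Sepp\"al\"a
\cite{BSe03} and Balacheff-Parlier-Sabourau \cite{BPS12}. For instance, for each
$\lambda<1$ every $X$ has $\lceil\lambda g\rceil$ homologically independent
loops of length at most $C_\lambda\log g$ \cite{BPS12}. For all $2g$ classes
there is no bound in terms of $g$, by the collar lemma.

We study $\lh$ under the Weil-Petersson probability measure $\Prob$ on the moduli
space $\M_g$. He-Shen-Wu-Xue \cite{HSWX} showed that on a typical surface the
first non-simple closed geodesic appears near length $\log g-\log\log g$. We show
that the length spectrum captures all of the homology almost immediately
afterwards.

\begin{theorem}\label{mt-1}
There is a universal constant $C>0$ such that for any function $\omega(g)\to\infty$,
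\[
\lim_{g\to\infty}\Prob\Big(\log g+\log\log g-\omega(g)<\lh(X)<\log g+C\log\log g\Big)=1.
\]
\end{theorem}

In particular, over every field, a typical surface has a homology basis of closed
geodesics of length $\log g+O(\log\log g)$ or less. Also, for \emph{every}
nontrivial abelian cover of $X$, some closed geodesic of at most this length does
not lift to a closed curve.

\begin{rem*}
\begin{enumerate}
\item As far as we know, the only earlier upper bound for a typical surface is
$\lh(X)\le2\operatorname{diam}(X)$. It gives $O(\log g)$ by
\cite{Mirz13,WX22}. Since $\operatorname{diam}(X)\ge\log g-O(1)$ for reasons of
area, this route can never give less than $2\log g-O(1)$.
\item The same factor $2$ appears in number theory. Under the generalized Riemann
hypothesis, the class group of a number field of discriminant $\Delta$ is
generated by prime ideals of norm $O(\log^2|\Delta|)$ \cite{Bach}. The exponent
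is expected to be $1+o(1)$; see \cite{BH93} for the case of $(\Z/n\Z)^\times$.
If $g$ plays the role of $\log|\Delta|$ and $e^{\ell}$ that of the norm, then
Theorem \ref{mt-1} is the analogue of the expected exponent.
\item We do not determine the coefficient of $\log\log g$. We expect the lower
bound to be the truth.
\end{enumerate}
\end{rem*}

The period lattice of the Jacobian of $X$ is isometric to $H^1(X;\Z)$ with the
Hodge norm $\|a\|^2=\int_X\eta_a\wedge*\eta_a$, where $\eta_a$ is the harmonic
form representing $a$. Let $\mu_1(X)\le\dots\le\mu_{2g}(X)$ be its successive
minima. Buser-Sarnak \cite{BS94} proved that $\mu_1^2$ is always $O(\log g)$,
whereas it can be of order $g$ for a general principally polarized abelian
variety. This was extended to $\mu_{\lceil\lambda g\rceil}$, for $\lambda<1$, in
\cite{BPS12}. For a random surface we obtain asymptotics up to the last minimum.

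\begin{theorem}\label{mt-2}
Fix $0<\epsilon<1$. With probability tending to $1$ as $g\to\infty$, the lattice
$H^1(X;\Z)$ is generated by classes with $\|a\|^2\le\frac{1+\epsilon}{\pi}\log g$,
and
\[
\frac{1-\epsilon}{\pi}\log g\le\mu_j(X)^2\le\frac{1+\epsilon}{\pi}\log g
\qquad\text{for all } g^{1-\epsilon/2}\le j\le2g.
\]
\end{theorem}

For other work on closed geodesics in this model, see \cite{MP19} for bounded
lengths, \cite{NWX23} for separating geodesics, and \cite{Huang} for the Poisson
law of figure-eight geodesics. Rudnick \cite{Rud} and Pirani \cite{Pir} study the
distribution of closed geodesics among homology classes, letting $g\to\infty$
before the length.

\medskip
\noindent\textbf{Strategy on the proof of Theorem \ref{mt-1}.}
The lower bound is a first moment estimate: at shorter lengths there are fewer
than $2g$ simple closed geodesics.

The upper bound is a statement about at least $2g$ geodesics at once, and about
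exponentially many characters of $H_1(X;\Z)$. Moments of bounded order, as used
in \cite{HSWX}, do not seem to reach it. We use the following four steps instead.

First, we choose about $g/(\log g)^{O(1)}$ independent random closed geodesics of
length about $\log^2g$. We twist by independent uniform amounts along those that
are simple and far from the others. By Wolpert's formula and the Selberg trace
formula, this changes the law of $X$ by $o(1)$ in total variation (Theorem
\ref{thm-twist}). So we may fix $X$ and use only the randomness of the geodesics
and the twists.

Second, a twist glues together two points that were far apart. Any two short
paths between these points become two short loops, and the difference of the
paths is then a difference of short loops. We show that if the classes obtained
so far have codimension $d$, then one more twist lowers the codimension on average
by at least $\kappa d$ (Proposition \ref{p-gain}). Here $\kappa g$ is as large a
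power of $\log g$ as we wish.

Third, each new twist also destroys the earlier paths that cross it. Averaging
over the number of geodesics shows that this loss is harmless (Proposition
\ref{p-iter}). Hence, after twisting, every curve that avoids the chosen
geodesics lies in the span of the short ones.

Finally, by the first step this conclusion also holds without twisting. But a
fixed curve of length $O(\log g)$ avoids the random geodesics with high
probability, so it lies in that span.

The scheme is modelled on sprinkling and switching in random graphs and on the
homological threshold of Linial-Meshulam \cite{LM06}. The idea of reducing the
corank one random step at a time, while controlling the relevant primes by a
determinant bound, is that of Hoffman-Kahle-Paquette \cite{HKP17}. The use of the
spectral gap for typical distances follows Golubev-Kamber \cite{GK19}, and its
use for random closed geodesics is close to Dozier-Sapir \cite{DS23}.

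\medskip
\noindent\textbf{Notations.}
The genus is always large, and ``with high probability'' means with probability
tending to $1$. Put
\[
\La=\log g,\quad B=\La^2,\quad w=A\log\La,\quad k=\lfloor ge^{-100w}\rfloor,\quad L=\La+405w .
\]
We write $f\prec h$ if $f\le Ch$, and $f\lesssim h$ if $f\le\La^Ch$. Here $C$ is
universal and does not depend on $A$. We write $f\asymp h$ if $f\prec h\prec f$.
The universal constant $A$ is chosen so large that each of the finitely many
factors $\La^C$ arising below is at most $e^{w/10}$. The metric ball is denoted
by $D(x,u)$.

\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{s-pre} collects the results we quote and some counting estimates.
Sections \ref{s-low} and \ref{s-upp} prove the two bounds in Theorem \ref{mt-1}.
Section \ref{s-jac} proves Theorem \ref{mt-2}.

\section{Preliminaries}\label{s-pre}

\subsection{The Weil-Petersson measure}
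In Fenchel-Nielsen coordinates the Weil-Petersson form is
$\sum d\ell_i\wedge d\tau_i$ \cite{Wol82}. Hence twisting along disjoint simple
closed geodesics, by amounts depending only on their lengths, preserves the volume.

Let $V_{g,n}(x)$ be the volume of the moduli space with boundary lengths $x$. Put
$V_{g,n}=V_{g,n}(0)$ and $V_g=V_{g,0}$. For an ordered simple multi-curve
$\Gamma=(\gamma_1,\dots,\gamma_j)$, let $V(\Gamma,x)$ be the product of the
volumes of the complementary pieces. Mirzakhani's integration formula
\cite[Theorem 7.1]{Mirz07} gives, for $F\ge0$,
\begin{equation}\label{e-mif}
\int_{\M_g}\sum_{\Gamma'\in{\rm Mod}\cdot\Gamma}F(\ell_{\Gamma'}(X))\,dX
\le\int_{\R_+^j}F(x)V(\Gamma,x)\,x_1\cdots x_j\,dx .
\end{equation}
Put $\mathcal V_r=V_{r/2+1,0}$ for even $r$ and $\mathcal V_r=V_{(r+1)/2,1}$ for
odd $r$. By \cite[Lemma 3.2, Theorem 3.5]{Mirz13} and
\cite[Lemmas 20 and 24]{NWX23} (see also \cite[Section 2.3]{HSWX}),
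\begin{equation}\label{e-vol}
\begin{gathered}
V_{g,n}(x)\le V_{g,n}\prod_i\frac{\sinh(x_i/2)}{x_i/2},\qquad
\mathcal V_{r+1}\asymp r\mathcal V_r,\\
\sum V_{g_1,n_1}\cdots V_{g_q,n_q}\prec (C/r)^{q-1}\mathcal V_r\quad(r\ge2).
\end{gathered}
\end{equation}
In the last sum the $n_i$ are fixed, and the $g_i$ vary subject to
$2g_i-2+n_i\ge1$ and $\sum(2g_i-2+n_i)=r$.

\begin{lemma}\label{l-first}
\begin{enumerate}
\item For $F\ge0$, the expected value of $\sum_{\gamma\ \rm simple}F(\ell_\gamma)$
is $\prec\int_0^\infty F(x)\frac{\cosh x-1}{x}\,dx$.
\item With high probability, every connected subsurface of $X$ with geodesic
boundary and $1\le m=|\chi|\le\La^2$ has boundary length at least $m\La/4$. Two
boundary components are allowed to coincide in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from \eqref{e-mif} and \eqref{e-vol}.

For (2), the subsurface has at most $m+2$ boundary components. There are at most
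$(Cm)^{Cm}$ choices for its type, for the pairs of boundary components that
coincide, and for the distribution of the others among the complementary pieces.
For each choice, the volumes at boundary length zero, summed over the genera of
the pieces, total at most $(Cm)^m(C/g)^mV_g$. Each curve contributes a factor
$4\sinh^2(x/2)/x\le e^x$ to \eqref{e-mif}. So the expected number of such
subsurfaces with boundary length at most $b$ is at most $e^{2b}(\La^C/g)^m$. Take
$b=m\La/4$ and sum over $m$.
\end{proof}

\subsection{Good surfaces}
We use the following quantitative form of the theorem of Anantharaman-Monk \cite{AM}.

\begin{theorem}[Hide-Macera-Thomas \cite{HMT}]\label{thm-gap}
There is $c>0$ such that with high probability $\lambda_1(X)\ge\frac14-g^{-c}$.
\end{theorem}

\begin{definition}
A surface $X\in\M_g$ is \emph{good} if
\[
\lambda_1(X)\ge\tfrac14-\La^{-4},\qquad \sys(X)\ge\La^{-1},\qquad
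\sum_{\gamma\ {\rm simple},\ \ell_\gamma\le B}e^{-\ell_\gamma}\le\La .
\]
\end{definition}

By Theorem \ref{thm-gap}, Lemma \ref{l-first}(1) and Markov's inequality, $X$ is
good with high probability. We also recall that every $X\in\M_g$ has
$\prec ge^u$ primitive closed geodesics of length at most $u$
\cite[Theorems 4.1.6 and 6.6.4]{Buser}.

\subsection{Counting geodesic arcs}
Let $n(x,y;u)$ be the number of lifts of $y$ within distance $u$ of a fixed lift
$\tilde x$ of $x$. Let $n^s(x;u)$ be the number of geodesic loops at $x$ of length
at most $u$ that are freely homotopic to a simple closed geodesic.

\begin{lemma}\label{l-arcs}
Let $X$ be good, $x,y\in X$ and $0\le u\le2B$.
\begin{enumerate}
\item $n(x,y;u)\lesssim e^u/g+e^{u/2}$. If $u\ge3\La$, then $n(x,y;u)\asymp e^u/g$.
\item The function $y\mapsto\int_{D(\tilde x,1)}n(x',y;u)\,dx'$ differs from its
mean by $\lesssim e^{u/2}$ in $L^2(X)$.
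\item If $u\le B$, then $\int_Xn^s(x;u)\,dx\lesssim e^u$. In particular
$\area\{\inj\le u/2\}\lesssim e^u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf A_u$ be the operator with kernel $n(\cdot,\cdot;u)$. It acts on
constants by $b(u)=2\pi(\cosh u-1)$. The spherical function with eigenvalue
$\frac14+r^2$ is $\prec(1+\rho)e^{-\rho/2+|\operatorname{Im}r|\rho}$ at distance
$\rho$. For nonconstant eigenfunctions $|\operatorname{Im}r|\le\La^{-2}$. So on
functions of mean zero, $\mathsf A_u$ has norm $\prec(1+u)e^{u/2}$.

The systole bound gives $n(x,y;1)\lesssim1$, so $\|n(x,\cdot;1)\|_2\lesssim1$.
This proves (2). It also shows that the kernel of
$\mathsf A_1\mathsf A_u\mathsf A_1$ differs from $b(1)^2b(u)/\area(X)$ by
$\lesssim e^{u/2}$. That kernel lies between $b(1)^2n(x,y;u-2)$ and
$b(1)^2n(x,y;u+2)$, which proves (1).

In the annular cover of a closed geodesic of length $\ell\le u$, the points
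displaced by at most $u$ have area at most
$2\ell\sinh(u/2)/\sinh(\ell/2)\prec(1+\ell)e^{u-\ell}$. Summing over simple closed
geodesics gives the first bound in (3). The second follows because a shortest
loop at a point is simple.
\end{proof}

\section{Lower bound}\label{s-low}

The following observation is standard; compare \cite{BPS12}.

\begin{lemma}\label{l-straight}
The subgroup of $H_1(X;\Z)$ generated by the closed curves of length at most $u$
is generated by the isometrically embedded closed geodesics of length at most
$u$. These are simple.
\end{lemma}

\begin{proof}
Suppose that two points of a closed geodesic $\gamma$ are closer in $X$ than
along $\gamma$. The shortcut expresses $[\gamma]$ as a sum of the classes of two
strictly shorter closed curves. There are finitely many closed geodesics of
length at most $u$, so we conclude by induction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{mt-1}]
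We may assume that $\omega(g)\le\log\La$. Put $u=\La+\log\La-\omega(g)$. If
$\lh(X)\le u$, then by Lemma \ref{l-straight} there are at least $2g$ simple
closed geodesics of length at most $u$. By Lemma \ref{l-first}(1) their expected
number is $\prec e^u/u\prec ge^{-\omega(g)}$. Apply Markov's inequality.
\end{proof}

\section{Upper bound}\label{s-upp}

Since $L=\log g+405A\log\log g$, it suffices to prove the following.

\begin{theorem}\label{thm-upp}
With high probability, $\lh(X)\le L$.
\end{theorem}

\subsection{Random closed geodesics}
Let $A_0$ be a large universal constant, specified in the proof of Lemma
\ref{l-two}. Fix a smooth function $0\le\psi\le1$ that is supported in
$[-2A_0,2A_0]$ and equals $1$ on $[-A_0,A_0]$. Put
\[
m(\ell)=\frac{\ell\,\psi(\ell-B)}{2\sinh(\ell/2)},\qquad
N(X)=\sum_\gamma m(\ell_\gamma),
\]
where $\gamma$ runs over oriented primitive closed geodesics. A \emph{random
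geodesic} $\beta$ equals $\gamma$ with probability $m(\ell_\gamma)/N(X)$. We
parametrize it by arclength from a uniformly random point. (If $N(X)=0$, choose
$\beta$ arbitrarily.)

\begin{lemma}\label{l-N}
Fix $c_0>0$. If $\lambda_1(X)\ge c_0$ and $\sys(X)\ge\La^{-1}$, then
$N(X)=N_0(1+O(g^{-2}))$, where $N_0\asymp e^{B/2}$ depends only on $g$.
\end{lemma}

\begin{proof}
Apply the Selberg trace formula \cite[Theorem 9.5.3]{Buser} to the function
$\psi(|u|-B)$, with Fourier transform $h$. The eigenvalue $0$ contributes
$N_0=2\int\psi(u-B)\cosh(u/2)\,du$.

The systole bound gives $n(x,x;u)\lesssim e^u$ for all $u$. So the heat trace at
time $t\le1$ is $\lesssim g/t$, and there are $\lesssim g(1+\lambda)$ eigenvalues
below $\lambda$. Each eigenvalue in $(0,\frac14)$ contributes
$\prec e^{(1/2-c)B}$, where $c=c(c_0)>0$. For real $r$ we have
$|h(r)|\prec(1+|r|)^{-4}$. So the remaining eigenvalues and the identity term
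contribute $\lesssim g$.

Proper iterates come from $\prec ge^{B/2}$ primitive geodesics, each contributing
$\prec Be^{-B/2}$. Since $e^{cB}$ exceeds every power of $g$, the lemma follows.
\end{proof}

Thus on a good surface each geodesic is chosen with probability $\prec Be^{-B}$.
The probability is $\asymp Be^{-B}$ if its length is within $A_0$ of $B$.

A closed geodesic is \emph{wide} if its distinct lifts are at distance at least
$2w$ from each other. It is then simple and has an embedded collar of width $w$
on each side. A finite multiset $Q\subset X$ is \emph{sparse} if
\begin{equation}\label{e-sparse}
\sum_{q\in Q}n(z,q;u)\le e^{w/10}\big(e^{-100w}+e^{-u/2}\big)e^u
\qquad(z\in X,\ 0\le u\le B).
\end{equation}
By Lemma \ref{l-arcs}(1), on a good surface any multiset of at most $B$ points is
sparse. A tuple of closed geodesics is \emph{sparse} if the multiset of their
points at integer times $0\le a\le\ell$ is sparse.

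\begin{lemma}\label{l-rand}
Let $X$ be good and let $\beta$ be a random geodesic.
\begin{enumerate}
\item For $q\in X$ and $0\le\rho\le\La$, we have
$\PP(d(\beta,q)\le\rho)\lesssim e^{2\rho}/g$.
\item $\PP(\beta\text{ is not wide})\lesssim e^{4w}/g$.
\item A tuple of at most $2k$ independent random geodesics is sparse with
probability at least $1-g^{-10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a geodesic is freely homotopic to a loop at $q$ of length at most
$B+2A_0+2\rho$. Apply Lemma \ref{l-arcs}(1).

(2) Suppose that $\beta$ is not wide. Then a subarc of some length
$u\le\ell_\beta/2$, closed up by an arc of length less than $2w$, is an essential
simple closed curve. Indeed, if $\beta$ is not simple, take a shortest subloop.
Otherwise take a shortest orthogeodesic from $\beta$ to itself.

Let $x$ be within distance $1$ of the start of this subarc; such $x$ fill an area
$\gtrsim1$. Then $\beta$ is freely homotopic to the product of that simple curve,
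based at $x$, and a second loop at $x$. So the number of such $\beta$ is
\[
\lesssim\sum_{u=0}^{\lceil B/2+A_0\rceil}\int_X n^s(x;u+2w+C)\,n(x,x;B-u+2w+C)\,dx
\lesssim \frac{e^{B+4w}}{g}.
\]

(3) Fix $z$ and $u$. Each geodesic contributes at most some
$M_u\lesssim e^u/g+e^{u/2}$ to the sum in \eqref{e-sparse}. Cover $D(\tilde z,u)$
by $\prec e^u$ unit balls and use (1). This shows that the expected contribution
of each geodesic is $\lesssim e^u/g$. By Chernoff's inequality, the sum exceeds
six times its mean plus $\La^2M_u$ with probability at most $2^{-\La^2}$. Take a
union bound over integers $u\le B+2$ and over $\lesssim g$ points $z$ forming a
$1$-dense set.
\end{proof}

The next lemma lets us prescribe two passages of $\beta$ while keeping the rest of
$\beta$ away from a sparse set.

\begin{lemma}\label{l-two}
Let $X$ be good, let $v_1,v_2$ be unit tangent vectors, and let $Q$ be a union of
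two sparse multisets. With probability $\gtrsim g^{-2}$ there is a time $t$ such
that:
\begin{enumerate}
\item[(a)] $\beta'(0)$ and $\beta'(t)$ are within $\frac1{100}$ of $v_1$ and $v_2$
respectively;
\item[(b)] $d(\beta(u),Q)>2w+2$ whenever $u\in\R/\ell_\beta\Z$ is at distance at
least $20w$ from both $0$ and $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $v_i$ to a geodesic segment $[a_i^-,a_i^+]$ of length $2R_0$ centered at
its base point $p_i$. By Lemma \ref{l-arcs}(1) there are $\asymp e^{B/2}/g$ arcs
from $a_1^+$ to $a_2^-$ with length in $[B/2-C,B/2]$.

Consider those that leave $a_1^+$ within a small angle $\theta_0$ of a given
direction. They pass within distance $O(1)$ of the point at distance
$\log(1/\theta_0)$ in that direction, so there are $\prec\theta_0e^{B/2}/g$ of
them. The same holds at the other end. We can therefore fix a universal
$\theta_0$ such that half of the arcs meet both segments at interior angles at
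least $\theta_0$. The same applies to arcs from $a_2^+$ to $a_1^-$.

Concatenate the two segments with two such arcs. Choose $R_0$ large in terms of
$\theta_0$, and then choose $A_0$ large. The closed geodesic in the resulting free
homotopy class has length within $A_0$ of $B$. It passes within $\frac1{200}$ of
$v_1$ and $v_2$ at times differing by some $t$ with $|t-B/2|\le A_0$.

A given closed geodesic arises in this way from $\lesssim1$ pairs of arcs, since
the pair is determined by a choice of lifts of the two segments along its axis.
The non-primitive geodesics number $\lesssim ge^{B/2}$ and are negligible. So (a)
holds, with $|t-B/2|\le A_0$, with probability $\gtrsim g^{-2}$.

Suppose that in addition (b) fails at a time $u$. By symmetry assume that
$20w\le u\le t/2$, and put $j=\lfloor u\rfloor$. Then $\beta$ is freely homotopic
to a product of three arcs through $p_1$, a point $q\in Q$, and $p_2$. The number
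of such products is at most
\[
\sum_{q\in Q}n(p_1,q;j+2w+C)\,n(q,p_2;\tfrac B2-j+2w+C)\,n(p_2,p_1;\tfrac B2+C).
\]
By \eqref{e-sparse} and Lemma \ref{l-arcs}(1), this is
$\prec e^{4.1w}(e^{-100w}+e^{-j/2})e^B/g^2$. Summing over $j$, the probability of
this failure is $\lesssim e^{-5w}g^{-2}$. By the choice of $A$, this is less than
half the probability found above.
\end{proof}

\subsection{Random twists}
Let $\vec\beta=(\beta_1,\dots,\beta_n)$ be a tuple of closed geodesics. Call
$\beta_i$ \emph{isolated} if it is wide and $d(\beta_i,\beta_j)\ge2w$ for all
$j\ne i$.

For $\theta\in[0,1)^n$, define $X^\theta$ as follows. Cut $X$ along each isolated
$\beta_i$, and glue the left side at $\beta_i(t)$ to the right side at
$\beta_i(t+\theta_i\ell_{\beta_i})$. All the $\beta_j$ remain closed geodesics of
the same lengths. We identify the homology groups of $X$ and $X^\theta$ through
the twist deformation. Curves that avoid the isolated geodesics then keep their
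classes.

\begin{theorem}\label{thm-twist}
Let $X$ be a Weil-Petersson random surface, and let $\beta_1,\dots,\beta_n$ be
independent random geodesics on it, where $n\le g$. For any $\theta\in[0,1)^n$,
the laws of $(X,\vec\beta)$ and $(X^\theta,\vec\beta)$ are at total variation
distance $o(1)$, uniformly in $n$ and $\theta$.
\end{theorem}

\begin{proof}
The pairs $(X,\vec\beta)$ form the quotient, by the mapping class group, of the
product of Teichm\"uller space with a countable set. Let $\nu$ be the measure on
it induced by the Weil-Petersson volume and counting measure. Where $N(X)>0$, the
law of $(X,\vec\beta)$ has $\nu$-density
\begin{equation}\label{e-dens}
V_g^{-1}N(X)^{-n}\prod_im(\ell_{\beta_i}).
\end{equation}

The set of isolated indices is unchanged by the twists. Indeed, failure of
isolation is witnessed by an intersection, or by a geodesic arc of length less
than $2w$ between the curves. We can take this arc to have interior disjoint from
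the curves, so it is unaffected by regluing along them. By Wolpert's formula, the
map $(X,\vec\beta)\mapsto(X^\theta,\vec\beta)$ is therefore a $\nu$-preserving
bijection.

Now let $X$ be good. We claim that Lemma \ref{l-N} applies to $X^\theta$. A closed
geodesic of $X^\theta$ either is a closed geodesic of $X$ or crosses a collar of
width $w$. So $\sys(X^\theta)\ge\La^{-1}$.

To bound $\lambda_1(X^\theta)$, let $f$ be a smooth function on $X^\theta$ with
mean $0$, norm $1$ and energy $\mathcal E$. Use Fermi coordinates $(\rho,t)$ on
one of the disjoint half-collars. For $\rho,\rho'\in[0,w]$, the Cauchy-Schwarz
inequality gives
\[
|f(\rho,t)-f(\rho',t)|^2\le\frac\pi2\int_0^w|\partial_\rho f|^2\cosh\rho\,d\rho .
\]
Average over $\rho'$ with weight $\cosh\rho'/\sinh w$. It follows that the
integral of $f^2$ over the $1$-neighborhood of the isolated geodesics is
$\prec\mathcal E+e^{-w}$.

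Multiply $f$ by a Lipschitz cutoff that vanishes on these geodesics and equals $1$
outside that neighborhood. The product is a function on $X$. It has energy
$\prec\mathcal E+e^{-w}$, and it is within $O(\sqrt{\mathcal E+e^{-w}})$ of $f$ in
$L^2$. Since $\lambda_1(X)\ge\frac15$, we get $\mathcal E\ge c_0$ for a universal
$c_0>0$. This proves the claim.

So for good $X$ the density \eqref{e-dens} changes by a factor
$(1+O(g^{-2}))^n=1+o(1)$. As $X$ is good with high probability, the theorem
follows.
\end{proof}

\subsection{Geometry of the cut surface}
In this subsection and the next, $X$ is good and $\vec\beta$ is a sparse, possibly
empty, tuple of at most $2k$ geodesics of length at most $B+2A_0$. Let $Y$ be the
complement of the isolated ones, with path metric $d_Y$. Let $T$ be the image of
$H_1(Y;\Z)$ in $H_1(X;\Z)$.

Fix a maximal $5$-separated subset of $X$. Call one of its points $y$
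\emph{clean} if $D(y,40w)$ is an embedded disc disjoint from all the curves of
$\vec\beta$. Put $r=\La+2w+1$.

\begin{lemma}\label{l-cut}
\begin{enumerate}
\item For every $z\in Y$, we have
$\area\{x;\ d_Y(z,x)>r\}\le e^{-w/4}\area(X)$.
\item $T$ is generated by closed curves in $Y$ of length at most $5\La$.
\item For every $z\in Y$ and every curve $\lambda$ of length at most $3\La$, there
are at least $e^{199w}$ clean points $y$ with $d_Y(z,y)\le402w$ and
$d(y,\lambda)\ge40w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By moving across a collar if necessary, we find $z'$ with $d_Y(z,z')\le w$ that is
at distance at least $w$ from the isolated geodesics.

Consider geodesic rays of length at most $2\La$ from a point $z''\in D(z',1)$.
A ray that meets an isolated geodesic passes within distance $1$ of a lift of one
of its integer points. This lift is at distance at least $w-2$ from the start of
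the ray. By \eqref{e-sparse}, the proportion of such \emph{blocked} directions is
\begin{equation}\label{e-block}
\prec\sum_{w-2\le u\le2\La+2}e^{-u}\cdot e^{w/10}\big(e^{-100w}+e^{-u/2}\big)e^u
\le e^{-3w/10}.
\end{equation}

(1) Let $F(x)=\int_{D(\tilde z',1)}n(z'',x;\La+w)\,dz''$. Its mean satisfies
$\bar F\asymp e^w$. Let $U$ be the set in (1). All arcs counted by $F(x)$ for
$x\in U$ are blocked, so $\int_UF\prec e^{-3w/10}\bar F\area(X)$. By Lemma
\ref{l-arcs}(2), the set $\{F<\bar F/2\}$ has area $\lesssim ge^{-w}$. These two
bounds give (1).

(2) By (1), $Y$ is connected and has diameter at most $2r$. So $\pi_1(Y)$ is
generated by loops of length at most $4r+1$.

(3) Consider the ball $D(\tilde z',400w)$ in the hyperbolic plane. Discard the
points in blocked directions, and the points that project to within $40w+5$ of
$\vec\beta$. By \eqref{e-sparse} the latter have area
$\prec e^{w/10}e^{-100w}e^{440w}e^{40w}$. So at least half of the ball remains.

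By Lemma \ref{l-arcs}(1), the projection to $X$ has multiplicity
$\lesssim e^{200w}$ on this ball. The image of the remaining part thus has area
$\gtrsim e^{200w}$. Remove from it the set $\{\inj\le40w+5\}$ and the
$(40w+5)$-neighborhood of $\lambda$. By Lemma \ref{l-arcs}(3) these have total
area $\lesssim e^{80w}$. Each point that is left lies within $d_Y$-distance $5$ of
a clean point of the required kind.
\end{proof}

\subsection{The gain from one twist}
\begin{definition}\label{d-rel}
Suppose that $\beta$ is an isolated member of a tuple, with twist parameter
$\theta$. A \emph{bridge} for $\beta$ is a path of length at most $L$ that leaves
the left side of $\beta$ at some $\beta(t)$ and arrives on the right side at
$\beta(t+\theta\ell_\beta)$. Its interior must avoid all isolated members of the
tuple.

Two bridges $\sigma,\sigma'$ with the same endpoints define a class
$[\sigma\sigma'^{-1}]\in H_1(X;\Z)$. Let $R(\beta,\theta)$ be the subgroup
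generated by these classes. If $\beta$ is not isolated, put $R(\beta,\theta)=0$.
\end{definition}

In the twisted surface each bridge closes up. So there $R(\beta,\theta)$ lies in
the span of the closed curves of length at most $L$.

For a subgroup $S\subset H_1(X;\Z)$ and a field $\F$, write $S_\F$ for the span of
$S$ in $H_1(X;\F)$. Put
\[
\kappa=e^{198w}/g .
\]

\begin{proposition}\label{p-gain}
Let $\F$ be a field and let $U\subset T_\F$ be a subspace of codimension $d$. Add
a random geodesic $\beta$ to the tuple $\vec\beta$, with an independent uniform
parameter $\theta\in[0,1)$. Then
\[
\E\big[\dim\,(R(\beta,\theta)_\F+U)/U\big]\ge\kappa d .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: independent loops at most base points.}
By Lemma \ref{l-cut}(2), choose closed curves $c_1,\dots,c_d$ in $Y$, of length at
most $5\La$, that are independent modulo $U$. Divide each $c_i$ into
$\prec\La$ arcs of length at most $1$.

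Say that a clean point $x$ \emph{sees} $c_i$ if $d(x,c_i)\ge500w$ and all division
points of $c_i$ are within $d_Y$-distance $r+5$ of $x$. The set
$\{\inj\le40w+5\}$, the $(40w+5)$-neighborhood of $\vec\beta$ and the
$(500w+5)$-neighborhood of $c_i$ all have area $o(g)$. So by Lemma
\ref{l-cut}(1), each $c_i$ is seen by $\succ g$ clean points.

If $x$ sees $c_i$, then $[c_i]$ is a sum of classes $[\tau\tau'^{-1}]$ of the
following kind. The paths $\tau,\tau'$ go from $x$ to a common division point $z$.
One is a shortest path in $Y$. The other is a shortest path to the previous
division point, followed by an arc of $c_i$.

Let $d(x)$ be the number of curves $c_i$ seen by $x$. We can then select $d(x)$
loops $\lambda_{x,j}=\tau\tau'^{-1}$ of this kind that are independent modulo $U$.
We have
\begin{equation}\label{e-dx}
d(x)\le d,\qquad \sum_{x\ \rm clean}d(x)\succ gd .
\end{equation}

\emph{Step 2: turning a loop into two bridges.}
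Fix $x$ and $\lambda=\lambda_{x,j}$, with far endpoint $z$. Fix one of the points
$y$ given by Lemma \ref{l-cut}(3). Extend both $\tau$ and $\tau'$ by one shortest
path in $Y$ from $z$ to $y$.

The discs $D(x,40w)$ and $D(y,40w)$ are embedded and disjoint. The two extended
paths meet the first disc only in two radii, and the second only in one radius.
The two radii at $x$ lie in a closed half-disc. Let $v_1$ be the unit vector at
distance $1$ from $x$, on the axis of the opposite half-disc and perpendicular to
that axis, oriented so that $x$ is on its left. Let $v_2$ be the unit vector at
distance $1$ beyond $y$, perpendicular to the continuation of the incoming radius,
oriented so that $y$ is on its right.

Let $Q$ consist of the integer points of $\vec\beta$, together with $x$, $y$ and
unit-spaced points along the two extended paths. Let $E(x,j,y)$ be the event that
the conclusion of Lemma \ref{l-two} holds for $v_1,v_2,Q$ with a time $t$
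satisfying $|\theta\ell_\beta-t|\le\frac1{10}$. Since $\theta$ is independent of
$\beta$,
\begin{equation}\label{e-E}
\PP(E(x,j,y))\gtrsim g^{-2}.
\end{equation}

Suppose that this event occurs. The two strands of $\beta$ at times within $20w$
of $0$ and of $t$ lie in the two discs. They miss the radii, and they stay more
than $2w$ away from $\vec\beta$. The rest of $\beta$ stays more than $2w$ away from
$\vec\beta$ and from both paths, by (b).

So if $\beta$ is wide, then it is isolated, and the other curves keep their status.
Join $\beta(0)$ to $x$, and $y$ to $\beta(\theta\ell_\beta)$, by segments of length
less than $2$. This turns the two extended paths into bridges, because their
lengths are at most $2+(r+6)+402w+2\le L$. Their difference is $[\lambda]$. Hence
$[\lambda_{x,j}]\in R(\beta,\theta)$.

\emph{Step 3: summation.}
On $E(x,j,y)$, the points $x$ and $y$ are within distance $2$ of $\beta(0)$ and
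$\beta(\theta\ell_\beta)$ respectively. They are therefore determined by
$(\beta,\theta)$. So the number $Z$ of events $E(x,j,y)$ that occur is at most $d$,
and the corresponding loops are independent modulo $U$.

The dimension in the statement is thus at least
$Z-d\cdot\mathbf 1_{\{\beta\text{ not wide}\}}$. By \eqref{e-dx}, \eqref{e-E} and
Lemma \ref{l-cut}(3), we have $\E Z\gtrsim de^{199w}/g$. Lemma \ref{l-rand}(2)
completes the proof.
\end{proof}

\subsection{Many twists}
Fix a good surface $X$. For $k\le n\le2k$, take independent random geodesics
$\beta_1,\dots,\beta_n$ and independent uniform parameters $\theta_i$. Define $Y$
and $T$ as before. For $0\le j\le k$, put
\[
W_j=\sum_{i\le j}R(\beta_i,\theta_i)\subset T .
\]

\begin{proposition}\label{p-iter}
For all but at most $4k/\log\La$ integers $n\in(k,2k]$, we have
$\PP(W_k\ne T)\le2\La/g$.
\end{proposition}

\begin{proof}
\emph{Step 1: one potential for all primes.}
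The subgroup $T$ consists of the classes whose intersection number with every
isolated $\beta_i$ is zero. So it is a direct summand of $H_1(X;\Z)$. Put
$d_\F=\dim T_\F/(W_j)_\F$, and abbreviate $d_{\F_p}$ to $d_p$. Then $d_p-d_\Q$ is
the $p$-rank of the torsion subgroup of $T/W_j$, which is also the torsion subgroup
of $H_1(X;\Z)/W_j$.

By Lemma \ref{l-cut}(2) for the empty tuple, $H_1(X;\Z)$ is generated by
$\prec g^6$ closed geodesics of length at most $5\La$. Intersection numbers with
them embed $H_1(X;\Z)$ as a direct summand of a standard lattice. The generators
of $W_j$ have length at most $2L\le5\La$, so each of their coordinates is
$\lesssim1$ in absolute value and their norms are at most $g^4$. By Hadamard's
inequality the torsion subgroup has order at most $g^{8g}$. Hence
$0\le\sum_p(d_p-d_\Q)\le g^2$.

Define
\[
\Psi_j=g^4d_\Q+\sum_p(d_p-d_\Q),\qquad f_n(j)=\E[\Psi_j].
\]
Then $\Psi_j$ is an integer in $[0,g^6]$. It is nonincreasing in $j$, and it
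vanishes only if $W_j=T$.

\emph{Step 2: two inequalities.}
We claim that for $k<n\le2k$ and $0\le j<k$,
\begin{align}
f_n(j+1)&\le f_n(j)-\tfrac\kappa4\big(f_{n-1}(j)-g^{-2}\big),\label{e-down}\\
f_n(j)&\ge\tfrac14\big(f_{n-1}(j)-g^{-2}\big).\label{e-up}
\end{align}
Remove $(\beta,\theta)=(\beta_{j+1},\theta_{j+1})$ from the list. Denote by
$Y',T',W_j',d'_\F,\Psi'$ the objects defined by the remaining $n-1$ geodesics. Then
$\E\Psi'=f_{n-1}(j)$.

Condition on the remaining data and assume that the remaining tuple is sparse. By
Lemma \ref{l-rand}(3), the other case contributes less than $g^{-2}$ to $\E\Psi'$.
Note that if $\beta$ is isolated, then the other curves keep their status. In that
case $Y=Y'\setminus\beta$ and $W_j\subset W_j'$.

To prove \eqref{e-down}, let $\gamma_\F$ be the dimension of $R(\beta,\theta)_\F$
modulo $(W'_j)_\F$. It is zero unless $\beta$ is isolated. So $d_\F$ drops by at
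least $\gamma_\F$ in passing from $j$ to $j+1$. By Proposition \ref{p-gain},
$\E\gamma_\F\ge\kappa d_\F'$. There are two cases.
\begin{itemize}
\item If $d'_\Q>0$, then $\Psi'\le2g^4d'_\Q$ and
$\Psi_j-\Psi_{j+1}\ge\frac12g^4\gamma_\Q$.
\item If $d'_\Q=0$, then $\sum_p\gamma_p\le\sum_pd'_p=\Psi'\le g^2$. Whether or not
$d_\Q$ drops, we get $\Psi_j-\Psi_{j+1}\ge\sum_p\gamma_p$.
\end{itemize}
In both cases the expected drop is at least $\kappa\Psi'/4$.

To prove \eqref{e-up}, use Lemma \ref{l-cut}(2) to choose $d'_\F$ closed curves in
$Y'$, of length at most $5\La$, that are independent modulo $(W_j')_\F$. Fix one of
them. By Lemma \ref{l-rand}(1) and (2), with probability at least $\frac12$ the
geodesic $\beta$ is isolated and misses this curve. When $\beta$ is isolated, the
curves that it misses lie in $T$ and are independent modulo $(W_j)_\F$. So
$\E d_\F\ge d_\F'/2$.

If $d_\Q'>0$, this gives $\E\Psi_j\ge\frac12g^4d'_\Q\ge\Psi'/4$. If $d_\Q'=0$, there
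are at most $g^2$ primes with $d_p'>0$. The sum of $d_p$ over these primes is at
most $\Psi_j$, so $\E\Psi_j\ge\Psi'/2$.

\emph{Step 3: averaging over $n$.}
Put $F_n(j)=f_n(j)+1/g$. For fixed $j$, the ratios $F_n(j)/F_{n-1}(j)$ with
$k<n\le2k$ are at least $\frac14$ by \eqref{e-up}, and their product is at most
$g^8$. So at most $2k/\log\La$ of them exceed $\La$. It follows that for all but
$4k/\log\La$ values of $n$, the inequality $F_n(j)\le\La F_{n-1}(j)$ holds for at
least half of the indices $j<k$.

Fix such an $n$ and suppose that $f_n(k)>2\La/g$. Then $f_n(j)>2\La/g$ for all
$j$. For the indices just found we get $f_{n-1}(j)-g^{-2}\ge f_n(j)/(4\La)$. Now
\eqref{e-down} gives
\[
f_n(k)\le g^6\Big(1-\frac{\kappa}{16\La}\Big)^{k/2}.
\]
Since $\kappa k\ge e^{97w}\ge\La^3$, the right side is less than $1/g$. This is a
contradiction. Hence $\PP(W_k\neq T)\le f_n(k)\le2\La/g$.
\end{proof}

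\subsection{Finish of the proof}

\begin{proof}[Proof of Theorem \ref{thm-upp}]
Let $S(X)\subset H_1(X;\Z)$ be the span of the closed geodesics of length at most
$L$. Say that $(X,\vec\beta)$ has property $(*)$ if every closed curve disjoint
from all the $\beta_i$ has its class in $S(X)$.

Take $X$ Weil-Petersson random. Independently take $n$ uniform in $(k,2k]$, and
then take $\vec\beta$ and $\theta$ as above. We observed after Definition
\ref{d-rel} that $W_k\subset S(X^\theta)$. So $W_k=T$ implies $(*)$ for
$(X^\theta,\vec\beta)$. By Proposition \ref{p-iter}, this happens with high
probability. By Theorem \ref{thm-twist}, the untwisted pair $(X,\vec\beta)$ also
has property $(*)$ with high probability.

Now suppose that $X$ is good and $\lh(X)>L$. By Lemma \ref{l-cut}(2) for the empty
tuple, there is a closed curve $c$ of length at most $5\La$ with
$[c]\notin S(X)$. This curve depends only on $X$. By Lemma \ref{l-rand}(1), it
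meets some $\beta_i$ with probability $\lesssim k/g\le e^{-100w}$. So, conditionally
on such an $X$, property $(*)$ fails with probability $1-o(1)$. Therefore the set
of such $X$ has probability $o(1)$.
\end{proof}

This completes the proof of Theorem \ref{mt-1}.

\section{Successive minima of the Jacobian}\label{s-jac}

We identify $H^1(X;\Z)$ with $H_1(X;\Z)$ by Poincar\'e duality. Theorem \ref{mt-2}
is deduced from Theorem \ref{thm-upp} by comparing norm with length in both
directions. The first comparison uses the collar test form of Buser-Sarnak
\cite{BS94}.

\begin{proposition}\label{p-jup}
Fix $\epsilon>0$. With high probability, every isometrically embedded closed
geodesic $\gamma$ of length at most $L$ satisfies
$\|[\gamma]\|^2\le\frac{1+\epsilon}\pi\La$.
\end{proposition}

\begin{proof}
Fix $R$ such that $I=\int_{-R}^Rd\rho/\cosh\rho\ge\pi/(1+\epsilon/2)$. By Lemma
\ref{l-first}(1) and the area formula in the proof of Lemma \ref{l-arcs}(3), with
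high probability
\[
\sys(X)\ge\La^{-1/10}\quad\text{and}\quad\area\{\inj\le3R\}\le\La^{1/10}.
\]

For each lift of $\gamma$, with signed distance function $\rho$, take the form
$\mathbf 1_{\{|\rho|\le R\}}\,d\rho/(I\cosh\rho)$. The sum of these forms descends
to a closed form on $X$ that is dual to $\gamma$. The region where only one term
is nonzero contributes at most $\ell_\gamma/I$ to its energy.

Suppose that two lifts pass within distance $R$ of a lift of $x$. They give an arc
of length at most $2R$ with endpoints on $\gamma$ that is not homotopic into
$\gamma$. Since $\gamma$ is isometrically embedded, the endpoints are also joined
along $\gamma$ by an arc of length at most $2R$. Hence $\inj(x)\le3R$.

Moreover, $\gamma\cap D(x,R)$ is covered by $O(R)$ unit arcs of $\gamma$. By the
systole bound, $O_R(\La^{1/5})$ terms are nonzero at $x$. So these points
contribute $O_R(\La^{1/2})$ to the energy. The harmonic representative minimizes
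energy in its class, and the proposition follows.
\end{proof}

\begin{proposition}\label{p-jlow}
Fix $0<\epsilon<1$. With high probability, every $a\in H^1(X;\Z)$ with
$\|a\|^2\le\frac{1-\epsilon}\pi\La$ is a sum of classes of closed geodesics of
total length at most $(1-\epsilon/2)\La$.
\end{proposition}

\begin{proof}
Assume that $\lambda_1(X)\ge\frac15$ and that the conclusion of Lemma
\ref{l-first}(2) holds. Let $a\ne0$ and $\mathcal E=\|a\|^2$. Let $\ell$ be the
least total length of a multi-geodesic representing $a$. Let $f:X\to\R/\Z$ be a
harmonic map representing $a$, and put $\delta=\epsilon/16$. Implied constants in
this proof may depend on $\epsilon$.

Add a constant to $f$ so that $e^{2\pi if}$ has nonnegative real mean. The
Poincar\'e inequality for this function shows that $f^{-1}[\delta,1-\delta]$ has
area $O(\La)$. By the coarea formula, there are regular values
$t_0\in[\delta,2\delta]$ and $t_1\in[1-2\delta,1-\delta]$ whose level sets have
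length $O(\La)$.

For a regular value $t$, the level set $c_t$ represents $a$. By the maximum
principle none of its components bounds a disc. Let $\alpha(t)$ be its total
geodesic curvature. Lift a component to its annular cover, with Fermi coordinates
$(\rho,\tau)$. Its total curvature is $\pm\oint\sinh\rho\,d\tau$, the core has
length $|\oint d\tau|$, and the component has length at least
$\oint\cosh\rho\,|d\tau|$. The triangle inequality in $\R^2$, applied over all
components, gives
\begin{equation}\label{e-iso}
\operatorname{length}(c_t)^2\ge\ell^2+\alpha(t)^2 .
\end{equation}

Put $Z=f^{-1}[t_0,t_1]$ and $m=|\chi(Z)|$. By Gauss-Bonnet and \eqref{e-iso}, we
have $m=O(\La)$. The components of $Z$ other than annuli are isotopic to
subsurfaces with geodesic boundary, of no greater boundary length. So Lemma
\ref{l-first}(2) improves this bound to $m=O(1)$.

Let $\mathcal A(t)=\area f^{-1}[t_0,t]$. By Gauss-Bonnet again,
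\[
|\alpha(t)-\alpha(t_0)-\mathcal A(t)|\le2\pi m\qquad(t_0\le t\le t_1).
\]
Since $f$ is harmonic, $\int_{c_t}|\nabla f|=\mathcal E$ for every regular $t$. The
Cauchy-Schwarz inequality then gives
$\operatorname{length}(c_t)^2\le\mathcal E\mathcal A'(t)$. Combining this with
\eqref{e-iso} and substituting $s=\alpha(t_0)+\mathcal A(t)$, we obtain
\[
\frac{1-4\delta}{\mathcal E}
\le\int_{t_0}^{t_1}\frac{\mathcal A'(t)\,dt}{\ell^2+\alpha(t)^2}
\le\int_\R\frac{ds}{\ell^2+(|s|-2\pi m)_+^2}
=\frac\pi\ell+\frac{4\pi m}{\ell^2}.
\]
If $\ell>(1-\epsilon/2)\La$, this forces
$\pi\mathcal E\ge(1-3\epsilon/4-o(1))\La$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
The statement on generators, and hence the upper bound on all the $\mu_j$, follows
from Theorem \ref{thm-upp}, Lemma \ref{l-straight} and Proposition \ref{p-jup}.

By Proposition \ref{p-jlow} and Lemma \ref{l-straight}, the classes with
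$\|a\|^2\le\frac{1-\epsilon}{\pi}\La$ lie in the span of the simple closed
geodesics of length at most $(1-\epsilon/2)\La$. By Lemma \ref{l-first}(1), the
expected number of these geodesics is $\prec g^{1-\epsilon/2}/\La$. So with high
probability there are fewer than $g^{1-\epsilon/2}$ of them. This gives the lower
bound.
\end{proof}

\end{document}
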